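# Symplectic forms with one singular point

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed connected almost complex manifold of dimension $2n\ge 6$. We prove that every class $a\in H^2(M;\mathbb R)$ with $a^n>0$ contains a smooth closed 2-form that is symplectic except at one point. It also contains a near-symplectic form. Both statements follow from a relative h-principle: once a single overtwisted conical singularity is allowed, volume is the only obstruction to a formally solvable symplectic extension problem. We also obtain the h-principle for symplectic caps, the case left open by Eliashberg and Murphy.

## 1. Introduction

Auroux, Donaldson and Katzarkov [ADK] start from the fact that every closed oriented 4-manifold with $b_2^+>0$ carries a *near-symplectic* form: a closed 2-form that is symplectic except on some circles, where it vanishes transversely. They suggest that this is the first case of a hierarchy of conditions on closed 2-forms in every even dimension. The four-dimensional existence proof uses self-dual harmonic forms, which have no counterpart for 2-forms in higher dimensions.

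Behind this lies the symplectic existence problem. If $M^{2n}$ is closed and almost complex, and $a^n>0$, does $a$ contain a symplectic form? In dimension four the answer is no [Ta]. In higher dimensions the problem is open; see [Gh] for a recent account. The best general results known to us are the following.

- On open manifolds, symplectic forms satisfy an h-principle (Gromov [Gr]). It gives no control at infinity.
- Stably almost complex $2n$-manifolds carry folded forms (Cannas da Silva [Ca]). These degenerate along a hypersurface, across which $\omega^n$ changes sign.
- Near-symplectic forms exist in dimension four [Ho, GK]. Perutz and Vera extended the definition to all even dimensions, and Vera constructed examples from singular fibrations over symplectic manifolds [Ve].
- Eliashberg and Murphy [EM] proved an h-principle for cobordisms with overtwisted concave boundary and *nonempty convex boundary*. The size of the boundary is not controlled. On closed manifolds they obtain a form with one conical singularity on $X\#Z$, where $Z$ is already symplectic, in a class $a+C[\omega_Z]$ with $C$ large. They ask whether the convex boundary is needed.
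- Every closed contact manifold has some symplectic cap [CE, La], but the topology of the cap is not prescribed.

### Results

Throughout, $n\ge3$. A point is a **cone point** of a smooth closed 2-form $\omega$ if, in polar coordinates of some chart centred there,
$$\omega=d(e^{-1/r}\alpha),$$
where $\alpha$ is an overtwisted contact form on $S^{2n-1}$. So $\omega$ vanishes at that point, and a punctured neighbourhood is the negative end of a symplectization.

A **problem** $(X,\sigma,\eta)$ consists of a compact $2n$-manifold $X$, possibly with boundary and corners, a closed 2-form $\sigma$, and a nondegenerate 2-form $\eta$ equal to $\sigma$ near $\partial X$. We orient $X$ by $\eta^n$. A **solution** is a form $\omega=\sigma+d\gamma$, with $\gamma=0$ near $\partial X$, such that

- $\omega$ is symplectic outside a finite set $S$ of cone points;
- on $X\setminus S$, the form $\omega$ is homotopic to $\eta$ through nondegenerate forms fixed near $\partial X$.

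**Theorem A.** *A problem with $X$ connected has a solution if and only if $\int_X\sigma^n>0$. In that case it has a solution with at most one cone point.*

No convexity is assumed at the boundary, and the boundary may be empty.

**Theorem B.** *Let $M^{2n}$ be closed, connected and oriented, and let $p\in M$. Let $J$ be an almost complex structure on $M\setminus p$ inducing the orientation. Every $a\in H^2(M;\mathbb R)$ with $a^n>0$ contains a closed form that has a cone point at $p$ and is symplectic on $M\setminus p$, in the homotopy class of $J$.*

The hypotheses are clearly necessary. For example, a closed connected oriented 6-manifold has a closed 2-form that is nondegenerate off a point exactly when $w_2$ has an integral lift and some degree-two class has nonzero cube.

**Theorem C (caps).** *Let $X^{2n}$ be compact and connected. Let $\alpha$ be a contact form on $\partial X$, overtwisted on some component. Let $\eta$ be a nondegenerate form equal to $d(e^u\alpha)$ on a collar $[0,1)\times\partial X$, and let $a\in H^2(X,\partial X;\mathbb R)$. Then $a^n>0$ if and only if, for some $c>0$, there is a symplectic form of relative class $a$ that equals $c\eta$ near $\partial X$ and is homotopic to $c\eta$ relative to the boundary.*

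Here the relative class of $\omega$ is $[\omega-d\lambda]$, where $\lambda$ is any 1-form equal to $ce^u\alpha$ near $\partial X$.

Following [Ve], a closed 2-form $\omega$ is **near-symplectic** if $\omega^n\ge0$ and, at each degenerate point, its kernel $\mathcal K$ has dimension four and the intrinsic derivative $\mathcal K\to\Lambda^2\mathcal K^*$ has rank three. For $n=2$ this is the definition in [ADK].

**Theorem D.** *On a closed connected almost complex $2n$-manifold, every class $a$ with $a^n>0$ contains a near-symplectic form. Its degeneracy locus can be taken to be two $(2n-3)$-spheres inside a prescribed ball.*

The cone point cannot be omitted from Theorem A, since a ball with convex overtwisted boundary has no nonsingular solution [BEM]. Whether it can be omitted from Theorem B when $J$ extends over $p$ is the classical existence problem, which we do not settle.

### The method

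To each compactly supported Hamiltonian isotopy we attach a local problem, called a shell. The infimum of the areas at which the shell is solvable is a subadditive, conjugation-invariant cost, dominated by Hofer's norm (§3). The theorem of [EM] gives a very small gain over Hofer geometry near a Lagrangian skeleton (§4). A commutator identity makes this gain arbitrarily large (§5). The cost then vanishes on every isotopy with positive Calabi invariant (§6), and this local statement implies Theorem A (§7).

Several ideas are borrowed. Comparing shells through their Hamiltonians is modelled on [BEM]. The pair of functions in §5 is adapted from Bourgeois [Bo]. Section 6 uses Sikorav's commutator trick [Si] and the principle that rigidity concentrates on a skeleton [Bi, EnP]. Its last two steps follow the observation of Eliashberg and Polterovich [EP] that a degenerate bi-invariant pseudometric sees only the Calabi invariant.

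## 2. Preliminaries

Two facts follow directly from the definitions.

**(P1)** Solvability is unchanged if we add $d\gamma$ to $\sigma$ or homotope $\eta$, both away from $\partial X$. It is also unchanged by diffeomorphisms and by multiplying both forms by a positive constant.

**(P2)** Suppose that $\sigma=\eta$ outside finitely many compact pieces with disjoint interiors, and near their boundaries. If the problem on each piece is solvable, so is the whole problem.

We quote four results.

**(G)** (Gromov; [Gr], [EMi, Ch. 10].) If $X$ is connected, the first two changes in (P1) can be used to arrange that $\sigma=\eta$ outside a ball in the interior of $X$.

**(M)** (McDuff; [Mc], [EMi, Ch. 10].) On a closed odd-dimensional manifold, a path of 2-forms of maximal rank with exact endpoints is homotopic, through such paths with fixed endpoints, to a path of exact forms of maximal rank.

**(O)** Every almost contact structure on a closed manifold is homotopic to an overtwisted contact structure [BEM]. If $(N,\alpha)$ is overtwisted, so is $(N\times\mathbb C,\alpha+\lambda_{\rm st})$, where $\lambda_{\rm st}=\frac12(x\,dy-y\,dx)$ [CMP].

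For the fourth result, let $X^{2n}$ be compact and connected, with $\partial X=N_-\cup V\cup N_+$ and $N_\pm\ne\emptyset$. Let $\lambda$ be a 1-form and $\eta$ a nondegenerate 2-form, with $\eta=d\lambda$ near $\partial X$. Suppose that the Liouville field points inward along $N_-$ and outward along $N_+$. Suppose also that the side $V$, which may be empty, is swept out by Liouville trajectories running from $\partial N_-$ to $\partial N_+$. Attach the negative half of the symplectization of $N_-$, and extend $\lambda$ and $\eta$ over
$$\widehat X=\big((-\infty,0]\times N_-\big)\cup X .$$

**(EM)** (Eliashberg–Murphy.) *If some component of $N_-$ is overtwisted, there is a 1-form $\Lambda$ on $\widehat X$ with $d\Lambda$ symplectic and homotopic to $\eta$. Both $\Lambda-\lambda$ and the homotopy have compact support in the interior of $\widehat X$.*

This is [EM, Theorem 1.1] for sutured cobordisms, the setting in which that paper works from §2.1 on. That section also explains the passage between a suture and a side $V$. In [EM] the boundary forms are prescribed up to positive factors. Multiplying by a small constant and inserting pieces of symplectizations gives the normalization above.

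**Lemma 2.1.** *Without the overtwistedness assumption, the conclusion of (EM) holds if $d\Lambda$ is allowed one cone point.*

*Proof.* Remove a small ball from the interior of $X$. By (O), we may homotope $\eta$ so that near the new boundary sphere it equals $d(e^u\alpha)$, with $\alpha$ overtwisted and $u$ increasing into $X$. Redefine $\lambda$ as $e^u\alpha$ there, add the sphere to $N_-$, and apply (EM). Identify the new end with the punctured ball by $u=\text{const}-1/r$. Then $\Lambda$ extends smoothly over the centre, which is a cone point. ∎

**Lemma 2.2 (absorbing a cone point).** *Let $U$ be a connected manifold without boundary, and let $\omega$ be symplectic on $U$ except for one cone point $p$. Let $\eta$ be a nondegenerate form equal to $\omega$ outside a small conical neighbourhood of $p$. Suppose that $U$ contains a properly embedded codimension-zero piece*
$$E=\big((-\infty,0]\times N,\ d(e^u\alpha)\big),$$
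*disjoint from that neighbourhood, where $N$ is compact, connected and overtwisted, possibly with boundary. Then there is a compactly supported $\gamma$ such that $\omega+d\gamma$ is symplectic and homotopic to $\eta$ by a compactly supported homotopy.*

*Proof.* Let $C$ be a slightly larger closed conical neighbourhood of $p$. Join the interior of $\{0\}\times N$ to $\partial C$ by an arc outside $E\cup C$ that follows Liouville trajectories near its ends. The arc is isotropic. By the isotropic neighbourhood theorem it is the core of a thin embedded Weinstein 1-handle [We].

The union of $E$, $C$ and the handle carries a primitive $\lambda$ of $\omega$. It is a manifold $\widehat X$ as in (EM), with $N_-=\{-1\}\times N$. Take $\gamma=\Lambda-\lambda$. ∎

## 3. Shells and their cost

Put $m=n-1$. Let $Q\subset\mathbb R^{2m}$ be an open cube with the standard form $\omega_Q$. Our conventions are $\iota_{X_H}\omega_Q=dH$ and $\{F,G\}=dF(X_G)$. All Hamiltonians have compact support in $Q$.

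Let $\mathcal G$ be the group of compactly supported Hamiltonian isotopies of $Q$, modulo homotopy with fixed ends. Write $\varphi_K^t$ for the flow of $K$ and $[K]\in\mathcal G$ for its class. Time runs over $[0,1]$ unless we say otherwise. Recall that
$$[K']^{-1}[K]=[(K-K')\circ\varphi^t_{K'}],\qquad g^{-1}[K]g=[K\circ g].\tag{1}$$

Let $\Sigma$ be an oriented surface. Call a nondegenerate form on $\overline Q\times\Sigma$ **fibred** if it induces the product orientation and restricts to $\omega_Q$ on each $Q\times\{\rm pt\}$. At a point, such a form amounts to a complement to $TQ$ together with a positive area form on that complement. These choices form a contractible space. Hence two fibred forms that agree near the boundary are homotopic relative to the boundary.

Let $K$ have compact support in $Q\times(0,T)$, and let $\kappa>0$. Choose a nondecreasing $\chi:[0,\kappa]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $\kappa$. The **shell** of $K$ of **area** $\kappa T$ is the problem on $\overline Q\times[0,\kappa]_s\times[0,T]_t$ given by
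$$\sigma_K=\omega_Q+ds\wedge dt+d\big(\chi(s)K\,dt\big),$$
together with any fibred form equal to $\sigma_K$ near the boundary. We have
$$\sigma_K^n=n(1+\chi'K)\,\omega_Q^m\wedge ds\wedge dt.\tag{2}$$
In particular $\sigma_K$ is symplectic near the boundary. By (P1), solvability does not depend on $\chi$ or on the fibred form.

**Lemma 3.1.** *Solvability of a shell depends only on $[K]$ and on the area. It is preserved when the area increases.*

*Proof.* The substitution $(s,t)\mapsto(cs,t/c)$ lets us fix either $\kappa$ or $T$. Increasing $T$ and extending $K$ by zero preserves solvability.

Suppose $[K]=[K']$, with the same $\kappa$ and $T$. The loop $g_t=\varphi_{K'}^t(\varphi_K^t)^{-1}$ is contractible. Choose a contraction $g_{s,t}$ equal to $g_t$ near $s=\kappa$ and to the identity near the other three sides of the rectangle. Put $\Phi(z,s,t)=(g_{s,t}z,s,t)$.

The map $(z,t)\mapsto(\varphi_K^tz,t)$ pulls $\omega_Q+dK\wedge dt$ back to $\omega_Q$, and likewise for $K'$. Hence $\Phi^*\sigma_{K'}=\sigma_K$ near the whole boundary. Since $H_c^2(\mathbb R^{2n})=0$, the difference of these forms has a primitive vanishing near the boundary. Also, $\Phi$ pulls fibred forms back to fibred forms. Now apply (P1). ∎

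After reparametrizing time, every element of $\mathcal G$ has shells. Define the **cost** $\nu(\psi)\ge0$ of $\psi\in\mathcal G$ as the infimum of the areas of its solvable shells. Thus $\nu(\psi)=0$ means that all its shells are solvable.

**Lemma 3.2.** *The cost is finite and has the following properties.*

1. $\nu(\phi\psi)\le\nu(\phi)+\nu(\psi)$.
2. $\nu(g\psi g^{-1})=\nu(\psi)$.
3. *If $K\ge K'-\varepsilon$ with $\varepsilon\ge0$, then $\nu([K']^{-1}[K])\le\varepsilon$. Hence $\nu[K]\le\nu[K']+\varepsilon$.*

*Proof.* For the first property, take $\kappa=1$ and place two shells side by side in the $t$-direction. For the second, apply $g\times\mathrm{id}$.

For the third, (1) reduces us to $K'=0$. Take $T=1$ and any $\kappa>\varepsilon$. Reparametrize time with speed at most slightly greater than $1$, and choose $\chi'$ at most slightly greater than $1/\kappa$. Then (2) shows that $\sigma_K$ is itself a solution. ∎

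## 4. A small gain near a skeleton

Let $(W,\lambda_W)$ be a compact connected Liouville domain in $Q$, with $d\lambda_W=\omega_Q$ and Liouville field $Z_W$. Its skeleton is the largest compact $Z_W$-invariant subset. Let $\tau:W\to[0,1]$ be the continuous function that vanishes on the skeleton, equals $1$ on $\partial W$, and satisfies $Z_W\tau=\tau$ off the skeleton. A smooth function of $\tau$ that is constant near $\tau=0$ is smooth on $W$.

**Lemma 4.1.** *For every $\beta>0$ there are $c>0$ and a smooth function $K$ on $[0,1]$ with*
$$K(\tau)\le\beta\tau,\qquad K=-c\ \text{ near }0,\qquad K=0\ \text{ near }1,$$
*such that the Hamiltonians $K_\varepsilon=\varepsilon K(\tau/\varepsilon)$, extended by zero, satisfy $\nu[K_\varepsilon]=0$ for all $0<\varepsilon\le1$.*

*Proof.* Let $\mu_\tau$ be a smooth family of 1-forms on a surface $\Sigma$, independent of $\tau$ near $0$. Regard it as a 1-form $\mu$ on $W\times\Sigma$. Then $(d\mu)^2=0$, so
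$$(\omega_Q+d\mu)^n=n\,\omega_Q^m\wedge d_\Sigma\mu_\tau.\tag{3}$$
Thus $\omega_Q+d\mu$ is symplectic and fibred wherever $d_\Sigma\mu_\tau>0$.

*Step 1: a cobordism.* On $\mathbb R^2$ use the coordinates $r=\pi|z|^2$ and $\theta\in\mathbb R/\mathbb Z$. Fix $0<r_0<\min(1,\beta/3)$. Choose cutoff functions with values in $[0,1]$:

- $e(\tau)$, equal to $1$ for $\tau\le1/3$ and to $0$ for $\tau\ge2/3$;
- $\zeta(r)$, equal to $0$ near $0$ and to $1$ for $r\ge r_0$.

On $W\times\mathbb R^2$ put
$$\rho=r-e(\tau)\zeta(r),\qquad\lambda=\lambda_W+\rho\,d\theta .$$
By (3), $d\lambda$ is symplectic outside $B=\{\tau\le2/3,\ r\le r_0\}$. Outside $B$ we use $\rho$ as a coordinate in place of $r$. The Liouville field is then $Z_W+\rho\,\partial_\rho$, which scales $\tau$ and $\rho$ at the same rate. Consider
$$\widehat X=\{r\le e(\tau)+\beta\tau\}\setminus\{\tau=0,\ r=1\}.$$
Its interior contains $B$. The Liouville field is tangent to the boundary face $\rho=\beta\tau$, and points outward along the face $N_+=\{\tau=1\}$.

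Near the deleted set we have $\rho=r-1$. Let $R$ be a smoothing of $\max(\tau,|\rho|)$ that is homogeneous of degree one and equals $|\rho|$ where $\tau\le|\rho|/2$. For small $R_0>0$, the part $\{0<R\le R_0\}$ of $\widehat X$ near the deleted set is the negative half-symplectization of the compact contact manifold
$$N_-=\{R=R_0,\ \rho\le\beta\tau\}.$$
So $\widehat X$ has the form required in Lemma 2.1.

Take a fibred form $\eta$ equal to $d\lambda$ outside a small neighbourhood of $B$. Lemma 2.1 gives a form $d\Lambda$ with one cone point, homotopic to $\eta$. Choose a compact set $C\subset\operatorname{int}\widehat X$ that contains $B$ and the supports of $\eta-d\lambda$, of $\Lambda-\lambda$, and of the homotopy.

*Step 2: moving the boundary inward.* Since $C$ is compact, there are $\delta,c>0$ with
$$C\subset\{\tau<1-3\delta,\ \ r<e(\tau)+\beta\tau-2c\}.$$
Decrease $c$ so that $e(\tau)+\beta\tau-2c>r_0$ for all $\tau$. Choose a smooth $H(\tau)$ with $\beta\tau-2c\le H\le\beta\tau$ and $H=-c$ near $0$. Since $1-3\delta>2/3$, we have $H>0$ for $\tau\ge1-3\delta$.

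Rescaling $r$ by a function of $\tau$ identifies $\{r\le e(\tau)+H(\tau)\}$ with $W\times D$, where $D$ is a disc. We may take $\eta=d\lambda+f\,dr\wedge d\theta$ in Step 1, for a suitable function $f\ge0$. This form is still fibred after the rescaling. The form $d\lambda$ becomes $\omega_Q+d\mu'$, where
$$\oint_{\partial D}\mu'_\tau=H(\tau).$$
Moreover $d_D\mu'_\tau>0$ near $\partial D$, and on all of $D$ when $\tau\ge1-3\delta$. By Step 1, this problem has a solution that differs from $\omega_Q+d\mu'$ only inside $\{\tau<1-3\delta\}\times\operatorname{int}D$.

Let $K$ be $H$ multiplied by a cutoff equal to $1$ for $\tau\le1-\delta$ and to $0$ near $\tau=1$.

*Step 3: insertion into a shell.* Let $\kappa>0$ be arbitrary and put $\Sigma=[0,\kappa]\times[0,1]$. Let $b(t)\ge0$ be a bump function on $(0,1)$ with integral $1$. Over $W$, a shell of $[K]$ is given by $\omega_Q+d\mu$, where
$$\mu_\tau=\big(s+K(\tau)\chi(s)b(t)\big)dt,\qquad\oint_{\partial\Sigma}\mu_\tau=\kappa+K(\tau).$$
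Place $D$ in the interior of $\Sigma$. For $\tau\le1-\delta$, the periods of $\mu_\tau$ on $\partial\Sigma$ and of $\mu'_\tau$ on $\partial D$ differ by $\kappa>0$. Hence $\mu'_\tau$ extends over the annulus $\Sigma\setminus D$, with positive differential, so as to equal $\mu_\tau$ near $\partial\Sigma$. Indeed, choose an area form of total area $\kappa$ with the prescribed boundary germs, and use that integration detects $H^2_c$ of the annulus. The extension can be chosen smoothly in $\tau$, and independent of $\tau$ near $0$.

For $\tau\in[1-2\delta,1-\delta]$, both $\mu'_\tau$ and $\mu_\tau$ have positive differential on all of $\Sigma$. Interpolate convexly from $\mu'_\tau$ to $\mu_\tau$ over this interval, and use $\mu_\tau$ for larger $\tau$.

The resulting closed form differs from the shell form by the differential of a form vanishing near the boundary. By (3), it is symplectic and fibred outside the piece solved in Step 2. So (P1) and (P2) give $\nu[K]=0$.

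Finally, apply the Liouville flow of $W$ for time $\log\varepsilon$, together with $s\mapsto\varepsilon s$. This identifies a shell of $K_\varepsilon$ over $\{\tau\le\varepsilon\}$ with $\varepsilon$ times a shell of $K$ over $W$. Hence $\nu[K_\varepsilon]=0$. ∎

## 5. Amplifying the gain

Rescaling the cube only rescales the cost. In this section and the next we take $Q=(-1,4)^{2m}$, with coordinates $z_j=(x_j,y_j)$. For an integer $k\ge1$, put
$$\Gamma_1=\{(x,y)\in[0,3]^2:\ kx\in\mathbb Z\text{ or }ky\in\mathbb Z\},\qquad\Gamma=\Gamma_1^m .$$

**Lemma 5.1.** *For all $A,\delta>0$ there is a function $a\in C_c^\infty(Q)$ with $a\ge0$, with $a\ge A$ near $\Gamma$, and with $\nu[-a]<\delta$.*

*Proof. Step 1: a Liouville neighbourhood of $\Gamma$.* Let $h$ be a smooth $1/k$-periodic function with $h(x)=x$ near $0$. The form
$$\lambda_1=h(x)(1-h'(y))\,dy-h(y)\,dx$$
satisfies $d\lambda_1=dx\wedge dy$ near $\Gamma_1$. It restricts to zero on the edges and vanishes at the vertices. So its Liouville flow preserves $\Gamma_1$.

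Let $W_1$ be a thin regular neighbourhood of $\Gamma_1$. By Stokes' theorem, $\lambda_1$ has positive integral over each boundary circle of $W_1$. After adding an exact form supported near $\partial W_1$, it is positive along $\partial W_1$. Then $W_1$ is a Liouville domain whose function $\tau_1$ vanishes on $\Gamma_1$. The set $\{\tau_1>0\}$ is a finite union of cylinders $(0,1]\times\mathbb R/\ell\mathbb Z$, with $\lambda_1=\tau_1d\theta$. Let $\ell_{\min}$ and $\ell_{\max}$ be the smallest and largest of the periods $\ell$.

On $W_1^m$ put $M=\max_j\tau_1(z_j)$. Let $\tau$ be a homogeneous smoothing of $2M$ that satisfies $2M\le\tau\le3M$ and does not depend on $z_j$ where $\tau_1(z_j)<M/2$. Then $W=\{\tau\le1\}$ is a connected Liouville domain with function $\tau$, and $\Gamma\subset\{\tau=0\}$. Set
$$L=e^{4\pi/\ell_{\min}},\qquad\beta=\frac{2\pi}{3L\,\ell_{\max}}.$$
Take $K$ and $c$ from Lemma 4.1, and fix $\tau_0>0$ such that $K=-c$ on $[0,\tau_0]$. From now on $\varepsilon$ is small, and constants denoted $C$ do not depend on $\varepsilon$.

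*Step 2: two functions with almost nonnegative bracket.* Choose a smooth $u:[0,1]\to[0,\infty)$, vanishing near both endpoints, such that

- $u(v)\le\min(v,2L\varepsilon)$ for all $v$;
- $u(v)=v$ for $\tau_0\varepsilon/(3L)\le v\le L\varepsilon$;
- $u'\ge0$ on $[0,\frac12]$, and $|u'|\le C\varepsilon$ on $[\frac12,1]$.

Then $uu'\ge-C\varepsilon^2$. On each cylinder put
$$F_1=u(\tau_1)\cos(2\pi\theta/\ell),\qquad G_1=u(\tau_1)\sin(2\pi\theta/\ell),$$
and extend both by zero. Then $\{F_1,G_1\}=(2\pi/\ell)\,uu'$. Let $\xi$ be a cutoff on $(-1,4)^2$ equal to $1$ near $W_1$, and define
$$F=\sum_jF_1(z_j)\prod_{i\ne j}\xi(z_i),\qquad G=\sum_jG_1(z_j)\prod_{i\ne j}\xi(z_i).$$
Both functions vanish near $\{\tau=0\}$, and $|G|\le C\varepsilon$. Since $\xi$ commutes with $F_1$ and $G_1$,
$$\{F,G\}=\sum_j\{F_1,G_1\}(z_j)\prod_{i\ne j}\xi(z_i)^2\ \ge\ -C\varepsilon^2 .$$
Put $f=[F]$ and $g=[G]$, and let
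$$D_t=(F\circ\varphi_G^1-F)\circ\varphi_F^t=\int_0^1\{F,G\}\circ\varphi_G^s\circ\varphi_F^t\,ds .$$
We claim that, for $0\le t\le1$,
$$D_t\ge-C\varepsilon^2\ \text{ on }Q,\qquad D_t\ge\beta\tau-C\varepsilon^2\ \text{ on }\{\tau_0\varepsilon\le\tau\le\varepsilon\}.\tag{4}$$

The first inequality is immediate. For the second, note that both flows preserve $W_1^m$ and act on it factor by factor, with $|\dot\tau_1|\le(2\pi/\ell_{\min})\tau_1$. Let $\tau_0\varepsilon\le\tau(z)\le\varepsilon$ and $z'=\varphi_G^s\varphi_F^tz$. Then
$$\tau(z)/(3L)\le M(z')\le L\varepsilon .$$
So the summand of $\{F,G\}(z')$ whose index realizes $M(z')$ is at least $(2\pi/\ell_{\max})M(z')\ge\beta\tau(z)$. The other summands are at least $-C\varepsilon^2$. This proves (4).

*Step 3: the commutator identity.* Choose $a_0$ with $0\le a_0\le c\varepsilon$ and $a_0=c\varepsilon$ near $\Gamma$. Take its support inside an open set on which $F=G=0$ and $K_\varepsilon=-c\varepsilon$. In $\mathcal G$ put
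$$x=[F+a_0]^{-1},\qquad y=g^{-1}fg .$$
By (1), $xy$ is generated by $D_t-a_0$. By (4) and the choice of $a_0$,
$$D_t-a_0\ge K_\varepsilon-C\varepsilon^2\quad\text{on }Q.$$
Lemmas 3.2 and 4.1 therefore give $\nu(xy)\le C\varepsilon^2$.

In any group, $x^Ny^N$ is the product of the $N$ conjugates $x^i(xy)x^{-i}$, taken in the order $i=N-1,\dots,0$. Hence $\nu(x^Ny^N)\le CN\varepsilon^2$. Since $F$ and $a_0$ have disjoint supports, $x^N=[-Na_0]f^{-N}$. Thus
$$[-Na_0]=(x^Ny^N)\cdot g^{-1}\cdot(f^{-N}gf^N),$$
and Lemma 3.2 yields
$$\nu[-Na_0]\le CN\varepsilon^2+2\max|G| .$$
Take $N=\lceil A/(c\varepsilon)\rceil$ and $a=Na_0$. The right side is $O(\varepsilon)$, so it is less than $\delta$ for small $\varepsilon$. ∎

## 6. Positive Calabi invariant implies zero cost

**Proposition 6.1.** *If $\int\!\!\int_QK_t\,\omega_Q^m\,dt>0$, then $\nu[K]=0$.*

*Proof.* Let $\mathcal N$ be the set of $H\in C_c^\infty(Q)$ such that $\nu[cH]=0$ for every $c\in\mathbb R$.

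*Step 1: $\mathcal N$ contains a nonzero function.* Let $g\ne0$ be a bump function supported in $(0,1)^2$, with $0\le g\le1$. Put $v=(0,2)$ and
$$f(z)=g(z)-g(z-v),\qquad H=\prod_{j=1}^mf(z_j).$$
Fix $c\ne0$ and a large integer $k$. Apply Lemma 5.1 with $A=|c|$ and $\delta=1/k$. We obtain $a$ and a neighbourhood $U_1$ of $\Gamma_1$ such that $a\ge|c|$ on $U_1^m$.

Choose a $(\frac1k\mathbb Z)^2$-periodic function $w:\mathbb R^2\to[0,1]$ that vanishes near all the grid lines and equals $1$ on $[0,3]^2\setminus U_1$. Choose $\tilde g$, supported in $(0,1)^2$ and locally constant near $\operatorname{supp}w$, with $0\le\tilde g\le1$ and $|\tilde g-g|\le C/k$. Here $C$ does not depend on $k$. One obtains $\tilde g$ by composing $g$ with a map that preserves each grid cell and collapses a large concentric square to its centre.

Define $\tilde f$ and $\tilde H$ from $\tilde g$ as above. Then $|\tilde H-H|\le C/k$. Write $\tilde H=H_0+H_1+\dots+H_m$, where
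$$H_0=\tilde H\prod_{i=1}^m(1-w(z_i)),\qquad H_j=\tilde H\,w(z_j)\prod_{i<j}(1-w(z_i))\quad(j\ge1).$$
Since $\{w,\tilde f\}=0$, these functions Poisson commute. Hence $[c\tilde H]=\prod_j[cH_j]$.

The function $H_0$ vanishes outside $U_1^m$, and $|H_0|\le1$. So $cH_0\ge-a$, and $\nu[cH_0]\le1/k$.

Now let $j\ge1$, and let $T_j$ be translation by $v$ in the variable $z_j$. Then $H_j=P_j-P_j\circ T_j^{-1}$, where $P_j$ is obtained from $H_j$ by replacing $\tilde f(z_j)$ with $\tilde g(z_j)$. Choose a periodic function $h$ with $|h|\le1/k$ and with $h'=1$ near the projection of $\operatorname{supp}w$ to the $x$-axis. Let $S$ be $-2h(x_j)$ times a cutoff equal to $1$ near $[0,3]^{2m}$. Then $\varphi_S^1=T_j$ on $\operatorname{supp}P_j$. The two terms of $H_j$ have disjoint supports, so
$$[cH_j]=[cP_j]\,[S]\,[cP_j]^{-1}\,[S]^{-1}.$$
Therefore $\nu[cH_j]\le2\max|S|\le4/k$.

Altogether $\nu[cH]\le(C|c|+1+4m)/k$. Letting $k\to\infty$ gives $H\in\mathcal N$.

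*Step 2: $\mathcal N$ contains every function of integral zero.* By Lemma 3.2, $\mathcal N$ is invariant under Hamiltonian diffeomorphisms and closed under uniform limits within $C_c^\infty(Q)$.

It is also a vector space. Indeed, let $H',H''\in\mathcal N$. The product $[H'/N][H''/N]$ is generated by a Hamiltonian within $O(N^{-2})$ of $(H'+H'')/N$. So $\nu[(H'+H'')/N]=O(N^{-2})$, and therefore $\nu[H'+H'']=O(N^{-1})$. Let $N\to\infty$, and argue in the same way for multiples.

Consequently, for $H'\in\mathcal N$ and $P\in C_c^\infty(Q)$,
$$\{H',P\}=\lim_{t\to0}\,(H'\circ\varphi_P^t-H')/t\ \in\ \mathcal N .$$
The function $H$ of Step 1 has a regular point. Given a point $q\in Q$ and a coordinate function $l$, Darboux's theorem provides a Hamiltonian diffeomorphism $\varphi$ with $H\circ\varphi=l+\text{const}$ near $q$. Thus $\mathcal N$ contains all first partial derivatives of functions supported near $q$. By a partition of unity, it contains those of every function in $C_c^\infty(Q)$. These derivatives span the functions of integral zero.

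*Step 3: time-dependent Hamiltonians.* Fix a bump function $b\ge0$ of integral $1$. Write $K_t=K_t^0+c(t)b$, with $K_t^0\in\mathcal N$. By hypothesis, $\int_0^1c(t)\,dt>0$. By Lemma 3.2(3), the isotopy over $[i/N,(i+1)/N]$ equals
$$[K^0_{i/N}/N]\cdot[c(i/N)\,b/N]\cdot e_i,\qquad\nu(e_i)=O(N^{-2}),$$
uniformly in $i$. Multiply these expressions and collect the factors involving $b$. This only conjugates the other factors, so
$$\nu[K]\le\nu\Big[\tfrac1N\textstyle\sum_ic(i/N)\,b\Big]+O(N^{-1}).$$
For large $N$ the Hamiltonian on the right is nonnegative, so its cost is zero. Hence $\nu[K]=0$. ∎

## 7. Proof of Theorem A

Necessity follows from Stokes' theorem, since $\int_X\sigma^n=\int_X\omega^n>0$. For sufficiency we first treat cylinders over the oriented sphere $Y=S^{2n-1}$.

### Paths of 1-forms

Call a 1-form $\lambda$ on $Y$ **regular** if $(d\lambda)^m$ is nowhere zero. Call a 1-form $\vartheta$ **$\lambda$-positive** if $\vartheta\wedge(d\lambda)^m>0$. A path $\lambda_s$ of regular forms is **positive** if $\dot\lambda_s$ is $\lambda_s$-positive.

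A path of regular forms that is positive near its ends defines a problem on $Y\times I$:
$$\sigma=d\lambda_s+ds\wedge\dot\lambda_s,\qquad\eta=d\lambda_s+ds\wedge\vartheta_s .$$
Here $\vartheta_s$ is $\lambda_s$-positive and equals $\dot\lambda_s$ near the ends; the set of such choices is convex. Call a path **good** if it is homotopic, through paths of regular forms with fixed endpoints, to one whose problem is solvable.

Positive paths are good. Concatenations of good paths are also good. Indeed, both solutions equal $\sigma$ near the junction, and the corner can be smoothed through positive paths, because positivity is open in $\lambda$ and convex in $\dot\lambda$.

Define the helicity $\mathcal H(\lambda)=\int_Y\lambda\wedge(d\lambda)^m$. Then
$$\frac d{ds}\mathcal H(\lambda_s)=n\int_Y\dot\lambda_s\wedge(d\lambda_s)^m .\tag{5}$$

A **box** for $\lambda$ is an embedded $\overline Q\times[0,T]\subset Y$, for some cube $Q$, on which $d\lambda=\omega_Q$ and $dt$ is $\lambda$-positive. Every point lies in the interior of a box.

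Boxes persist under perturbation. Suppose a compact set lies in the interior of a box for $\lambda$, and $\lambda'$ is $C^\infty$-close to $\lambda$. Then that set lies in the interior of a slightly smaller box for $\lambda'$, with the same function $t$. To see this, straighten $d\lambda'$ on $\{t=0\}$ by Moser's argument and flow along $\ker d\lambda'$.

**Lemma 7.1.** *A path of regular forms with $\frac d{ds}\mathcal H(\lambda_s)>0$ is good.*

*Proof.* Approximate the path by a fine polygonal path along whose segments the derivative (5) is still positive. By compactness it is enough to prove the following local statement.

> If $\lambda$ is regular and $\int\mu\wedge(d\lambda)^m>0$, then the segment from $\lambda'$ to $\lambda'+u\mu$ is good for all $\lambda'$ near $\lambda$ and all $u$ in some interval $(0,u_0]$.

Cover $Y$ by the interiors of boxes $B_1,\dots,B_J$ for $\lambda$, with time functions $t_j$. A top-degree form of integral zero is exact. By a partition of unity, it is therefore a sum of forms of integral zero supported in these interiors. It follows that we can write
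$$\mu\wedge(d\lambda)^m=\Omega+\sum_jK_j\,dt_j\wedge(d\lambda)^m,$$
where $\Omega>0$, each $K_j$ is supported in the interior of $B_j$, and each term of the sum has positive integral. Thus
$$\mu=\sum_{j=1}^J(K_j\,dt_j+\vartheta)$$
for a $\lambda$-positive form $\vartheta$. Choose also $\lambda$-positive forms $\vartheta_j$ on $Y$ with $\vartheta_j=dt_j$ on $B_j$.

Work in a convex neighbourhood of $\lambda$ in which regularity, the boxes, and all these strict inequalities persist. It suffices to join $\lambda'$ to $\lambda'+u(K_jdt_j+\vartheta)$ by a good path within this neighbourhood. First follow
$$\lambda'+s\vartheta_j+\chi(s)\,uK_j\,dt_j,\qquad0\le s\le\kappa .$$
Outside $\operatorname{supp}K_j$ this path is positive. Over the $j$-th box for $\lambda'$, its problem is exactly a shell of $uK_j$. By Proposition 6.1 that shell is solvable, however small $\kappa$ is. So this path is good.

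Then follow the segment with direction $u\vartheta-\kappa\vartheta_j$. It is positive if $\kappa$ is small compared with $u$, and it ends at the required form. ∎

**Lemma 7.2.** *Let $\lambda_s$, $0\le s\le1$, be a path of regular forms whose endpoints have positive helicity. It can be deformed to a good path, keeping $\lambda_1$ fixed and changing $\lambda_0$ only by positive constant factors.*

*Proof.* Choose boxes for $\lambda_s$ and nonzero bump functions $K_s\ge0$ in them, smoothly in $s$. The form $\lambda_s+RK_s\,dt_s$ is regular for every $R$. By (5), its helicity is an affine function of $R$ with positive slope. Choose $R=R(s)\ge0$, vanishing at the endpoints, so that the helicity becomes positive along the whole path.

Next multiply the path by a positive function $c(s)$ with $c(1)=1$. Since $\mathcal H(c\lambda)=c^n\mathcal H(\lambda)$, we can choose $c$ so that the helicity has positive derivative. Apply Lemma 7.1. ∎

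### Completion of the proof

Assume $\int_X\sigma^n>0$. By (G), we may suppose that $\sigma=\eta$ outside a ball $B$ and near $\partial B$. Since $X$ is connected, we can enlarge $B$ until its complement has arbitrarily small measure. So we may assume $\int_B\sigma^n>0$. It remains to solve the problem on $B$, which we identify with the unit ball.

Near $\partial B$, choose a primitive of $\sigma$ with no radial component. Its restrictions to the spheres of radius $r\in[r_1,1]$ form a positive path $\lambda_r$. For $r_1$ close to $1$,
$$\mathcal H(\lambda_{r_1})=\int_{B(r_1)}\sigma^n>0 .$$
Homotope $\eta$ so that it is the standard symplectic form near a small ball $B(r_0)$.

The restrictions of $\eta$ to the spheres of radius $r\in[r_0,r_1]$ form a path of 2-forms of maximal rank. This path determines $\eta$ on the annulus up to a convex choice. By (M), it is homotopic to the differential of a path of regular forms from a standard contact form to $\lambda_{r_1}$. Both endpoints have positive helicity. By Lemma 7.2 we may take this path to be good, after rescaling its initial form.

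Solve the problem of a suitable representative of this path. Attach a standard symplectic ball at the inner end and the positive path $\lambda_r$ at the outer end, smoothing the two junctions as above. We obtain a closed form $\omega$ on $B$ that equals $\sigma$ near $\partial B$. It is symplectic outside finitely many cone points, and homotopic to $\eta$ there. Since $H_c^2(\mathbb R^{2n})=0$, we have $\omega=\sigma+d\gamma$ with $\gamma=0$ near $\partial B$. So the problem is solvable.

Suppose the solution has two distinct cone points $p_0$ and $p$. By homotopy extension, $\omega$ can be changed near $p$ to a form that is nondegenerate there and still homotopic to $\eta$. Apply Lemma 2.2 to the interior of $X$ with all cone points except $p$ deleted, taking for $E$ a punctured conical neighbourhood of $p_0$. This gives a solution with one fewer cone point. Repeating the argument proves Theorem A. ∎

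## 8. Proofs of Theorems B, C and D

**Proof of Theorem C.** For a form $\omega$ as in the statement, Stokes' theorem gives
$$\int_X\omega^n=a^n-c^n\int_{\partial X}\alpha\wedge(d\alpha)^{n-1},$$
where $\partial X$ has the contact orientation. So $a^n>0$ is necessary.

Conversely, represent $a$ by a closed form $\sigma_0$ vanishing near $\partial X$. Let $\lambda$ be a 1-form equal to $e^u\alpha$ near $\partial X$. For small $c>0$, the problem $(X,\sigma_0+c\,d\lambda,c\eta)$ has positive volume. Solve it by Theorem A.

Attach the negative half-symplectization of $\partial X$. If there is a cone point, absorb it into an overtwisted end by Lemma 2.2. Then cut off the ends below the support of this modification, and identify the result with $X$ by stretching the collar. This decreases $c$ and preserves the relative class and the homotopy class. ∎

**Proof of Theorem B.** Remove a small open ball around $p$ to obtain $X$. By (O), the homotopy class of $J$ contains a form $\eta$ as in Theorem C, with $\alpha$ overtwisted. Apply Theorem C to $a\in H^2(X,\partial X;\mathbb R)\cong H^2(M;\mathbb R)$. Extend the resulting form over the ball as a cone, as in Lemma 2.1. Its primitive extends smoothly over $p$, so the extended form represents $a$. ∎

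**Proof of Theorem D.** *The local models.* Let $Z=S^{2n-3}\subset\mathbb C^{n-1}$, with its standard contact form $\alpha$. On $\mathbb R^3$ put, as in [ADK],
$$q=x_0^2-\tfrac12(x_1^2+x_2^2),\qquad h=x_0(x_1^2+x_2^2),$$
and let $\theta$ be the polar angle in the $(x_1,x_2)$-plane. The form $h\,d\theta=x_0(x_1dx_2-x_2dx_1)$ is smooth, and $d(h\,d\theta)=*dq$. Near $Z\times0$ in $Z\times\mathbb R^3$, consider the exact forms
$$\sigma_\pm=d\big((1\pm q)\alpha\pm h\,d\theta\big)=(1\pm q)\,d\alpha\pm(dq\wedge\alpha+*dq).$$
For any metric and functions $\phi>0$ and $P$ on $\mathbb R^3$, we have
$$(\phi\,d\alpha+dP\wedge\alpha+*dP)^n=n(n-1)\,\phi^{n-2}\,dP\wedge\alpha\wedge*dP\wedge(d\alpha)^{n-2}.\tag{6}$$
So $\sigma_\pm$ is symplectic off $Z\times0$. Along $Z\times0$, its kernel is the sum of the Reeb line and $\mathbb R^3$. The intrinsic derivative on this kernel has rank three, because $q$ is nondegenerate. Thus both models are near-symplectic.

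*The formal data.* Modify the function $x_0$ on a compact subset of $\mathbb R^3$ by creating a cancelling pair of critical points of indices $1$ and $2$. Call the result $P$. In oriented Morse charts at these two points, $P=\text{const}\pm q$.

Choose a metric that is Euclidean in these charts and at infinity. Choose $\phi>0$ equal to $1\pm q$ near the critical points and to $1$ at infinity. By (6), the form
$$\eta_1=\phi\,d\alpha+dP\wedge\alpha+*dP$$
is nondegenerate off two spheres $Z_\pm$, and it equals $\sigma_\pm$ near them. Outside a compact set it equals
$$\eta_0=d\alpha+dx_0\wedge\alpha+dx_1\wedge dx_2 .$$
The form $\eta_0$ is homotopic to $d(e^{x_0}\alpha)+dx_1\wedge dx_2$, which is the standard form on $(\mathbb C^{n-1}\setminus0)\times\mathbb C$. We can therefore embed a large compact part of $Z\times\mathbb R^3$ in the prescribed ball of our manifold $M$, and choose a nondegenerate form on $M$ equal to $\eta_0$ there. Replace $\eta_0$ by $\eta_1$, and call the result $\eta$.

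The models are exact, so $a$ has a representative $\sigma$ equal to $\eta$ near $Z_\pm$. Remove tubular neighbourhoods of $Z_\pm$ so thin that $\sigma^n$ has positive integral over the complement. That complement is connected. Theorem A now gives a closed form in the class $a$ that equals $\sigma_\pm$ near $Z_\pm$ and is symplectic elsewhere, except for at most one cone point.

*Removing the cone point.* By Lemma 2.2, it suffices to find a piece $E$ as in that lemma inside $M\setminus(Z_+\cup Z_-)$.

Near a Hopf circle in $Z$ there are coordinates $(\varphi,z)\in S^1\times\mathbb C^{n-2}$ with $\alpha=d\varphi+\lambda_{\rm st}(z)$. Setting $w=\sqrt{1+q}\,z$ gives
$$\sigma_+=d\big(q\,d\varphi+h\,d\theta+\lambda_{\rm st}(w)\big).$$
The Liouville flow of $q\,d\varphi+h\,d\theta$ scales $q$ and $h$ at the same rate. It identifies $S^1\times(\mathbb R^3\setminus0)$ with the symplectization of the compact manifold $N^3=\{q^2+h^2=1\}$. The disc $\{\varphi=0,\ x_0\ge0\}\subset N^3$ is tangent to the contact planes along its boundary, where $h=0$. So $N^3$ is overtwisted.

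By (O), $N^3\times\mathbb C^{n-2}$ contains a compact connected overtwisted domain $N$. Under the backward Liouville flow, $N$ converges uniformly to the Hopf circle in $Z_+$. A sufficiently low part of its symplectization therefore lies in the model neighbourhood and is properly embedded in $M\setminus(Z_+\cup Z_-)$. This is the required $E$.

Lemma 2.2 removes the cone point without changing the cohomology class or the form near $Z_\pm$. ∎

## References

[ADK] D. Auroux, S. K. Donaldson, L. Katzarkov, *Singular Lefschetz pencils*, Geom. Topol. 9 (2005), 1043–1114.

[BEM] M. S. Borman, Y. Eliashberg, E. Murphy, *Existence and classification of overtwisted contact structures in all dimensions*, Acta Math. 215 (2015), 281–361.

[Bi] P. Biran, *Lagrangian barriers and symplectic embeddings*, Geom. Funct. Anal. 11 (2001).

[Bo] F. Bourgeois, *Odd dimensional tori are contact manifolds*, Int. Math. Res. Not. (2002).

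[Ca] A. Cannas da Silva, *Fold-forms for four-folds*, J. Symplectic Geom. 8 (2010).

[CE] J. Conway, J. Etnyre, *Contact surgery and symplectic caps*, Bull. London Math. Soc. 52 (2020).

[CMP] R. Casals, E. Murphy, F. Presas, *Geometric criteria for overtwistedness*, J. Amer. Math. Soc. 32 (2019), 563–604.

[EM] Y. Eliashberg, E. Murphy, *Making cobordisms symplectic*, J. Amer. Math. Soc. 36 (2023), 1–29.

[EMi] Y. Eliashberg, N. Mishachev, *Introduction to the h-Principle*, American Mathematical Society, 2002.

[EnP] M. Entov, L. Polterovich, *Quasi-states and symplectic intersections*, Comment. Math. Helv. 81 (2006).

[EP] Y. Eliashberg, L. Polterovich, *Bi-invariant metrics on the group of Hamiltonian diffeomorphisms*, Internat. J. Math. 4 (1993).

[Gh] P. Ghosh, *Gauge theory and symplectic structures*, arXiv:2609.02699.

[GK] D. Gay, R. Kirby, *Constructing symplectic forms on 4-manifolds which vanish on circles*, Geom. Topol. 8 (2004), 743–777.

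[Gr] M. Gromov, *Partial Differential Relations*, Springer, 1986.

[Ho] K. Honda, *Transversality theorems for harmonic forms*, Rocky Mountain J. Math. 34 (2004), 629–664.

[La] O. Lazarev, *Maximal contact and symplectic structures*, J. Topol. 13 (2020); arXiv:1810.11728.

[Mc] D. McDuff, *Applications of convex integration to symplectic and contact geometry*, Ann. Inst. Fourier 37 (1987), 107–133.

[Si] J.-C. Sikorav, *Systèmes hamiltoniens et topologie symplectique*, Università di Pisa, 1990.

[Ta] C. H. Taubes, *The Seiberg–Witten invariants and symplectic forms*, Math. Res. Lett. 1 (1994), 809–822.

[Ve] R. Vera, *Near-symplectic 2n-manifolds*, arXiv:1211.5859.

[We] A. Weinstein, *Contact surgery and symplectic handlebodies*, Hokkaido Math. J. 20 (1991), 241–251.
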